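\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
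\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Cohen--Lenstra laws for abelian $t$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the distribution of the class module in the class number formula for
abelian $t$-modules. When the rank grows at least like the logarithm of the
height, we prove the Cohen--Lenstra law at all primes simultaneously, and with
it an analogue of Gauss's class number one conjecture. For Drinfeld modules of a
fixed rank $r\geq2$, we compute the moments attached to all modules of dimension
less than $q^r-1$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\noindent Throughout, $k$ is a finite field with $q$ elements, and dimensions
and degrees are taken over $k$. Let $K$ be an extension of $k(t)$ of finite
degree $m$ whose field of constants is $k$, and let $X$ be the corresponding
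smooth projective curve, of genus $g$. Write $R$ for the integral closure of
$k[t]$ in $K$, $z$ for $t$ regarded as an element of $R$, and $\infty$ for the
divisor of poles of $z$. Put $K_\infty=K\otimes_{k(t)}k((t^{-1}))$. Let
$\sO_\infty$ be its ring of integers, $\fm_\infty$ the radical of $\sO_\infty$,
and $\kappa=\sO_\infty/\fm_\infty$. For a maximal ideal $v$ of $R$, let
$\sO_v\subset K_v$ be the completions and $q_v=\#(R/v)$. The real-valued zeta
function of $R$ is $\zeta_R(s)=\prod_v(1-q_v^{-s})^{-1}$.

For a finite $k[t]$-module $M$, we denote by $\#M$ its cardinality and by $|M|$
the characteristic polynomial of $t$ on $M$. The set of $k[t]$-linear
surjections $H\to M$ is written $\Sur(H,M)$.

Following \cite{F}, an abelian $t$-module $E$ of dimension $n$ over $R$ is the
group $\mathbb G_{\rm a}^n$ with an action of $k[t]$ of the form
$$\varphi_E(t)=A_0+A_1\tau+\cdots+A_r\tau^r,\qquad A_s\in M_n(R),\quad
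(A_0-zI_n)^n=0,$$
where $\tau x=x^{(q)}$ raises each coordinate to the $q$-th power. For $n=1$ and
$A_r\neq0$ this is a Drinfeld module of rank $r$, with discriminant $A_r$. Let
$\exp_E:\Lie(E)(K_\infty)\to E(K_\infty)$ be the exponential. The class module
and the unit module of $E$ are
$$H(E/R)=\frac{E(K_\infty)}{E(R)+{\rm im}(\exp_E)},\qquad
U(E/R)=E(R)\cap{\rm im}(\exp_E).$$
Taelman \cite{T1,T2} for $n=1$, and Fang \cite{F} for all $n$, proved that
$H(E/R)$ is finite, that $\exp_E^{-1}(E(R))$ is a lattice of rank $nm$, and that
the special $L$-value of $E$ is given by the class number formula
\begin{equation}\label{cnf}
L(E/R)=[\Lie(E)(R):\exp_E^{-1}(E(R))]\cdot|H(E/R)|.
\end{equation}

As for number fields, this formula determines only the product of the regulator
and the class number. It does not say how often the class module is trivial, or
which modules occur. We answer these questions for $t$-modules counted by
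height.

\begin{defn}\label{family}
Fix $n$ and $A_0$, with $z^{-1}A_0\in M_n(\sO_\infty)$. (For $n=1$ there is no
choice: $A_0=z$.) Let $\beta_0\in M_n(\kappa)$ be the reduction of $z^{-1}A_0$.

(1) A \emph{type of degree} $r\geq1$ is a tuple
$\beta=(\beta_1,\ldots,\beta_r)\in M_n(\kappa)^r$. It is \emph{good} if
$\beta_r$ is invertible. We also write $\beta$ for the $k$-linear endomorphism
$\sum_{s=0}^r\beta_s\tau^s$ of $\kappa^n$, and we put
$$u=u(\beta)=nm-\dim\ker\beta\geq0.$$

(2) For $d\geq1$, let $\sF(\beta,d)$ be the finite set of all $E$ with
$\varphi_E(t)=\sum_{s=0}^rA_s\tau^s$ such that, for $1\le s\le r$, the matrix
$z^{-(q^s-1)d-1}A_s$ lies in $M_n(\sO_\infty)$ and reduces to $\beta_s$. We call
$d$ the \emph{height} of the family. Unless another set is specified, $\Pr$ and
$\Ex$ denote proportions and averages over $\sF(\beta,d)$.
\end{defn}

Every $E$ with the given $A_0$ lies in one of these families. The type plays the
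part of the signature of a number field, in the following sense.

\begin{lem}\label{rank}
If $\beta$ is good and $E\in\sF(\beta,d)$, then $U(E/R)$ has rank $u(\beta)$.
\end{lem}

For example, let $K=k(t)$ and $n=1$. Then $A_s$ is a polynomial of degree at
most $(q^s-1)d+1$, and $\beta_s$ is its coefficient in that degree. We have
$u=1$ (the real case) if $1+\beta_1+\cdots+\beta_r\neq0$, and $u=0$ (the
imaginary case) otherwise.

Our first theorem gives the distribution of the whole class module exactly.

\begin{thm}\label{global}
Let $\beta$ be a type of degree $r$. Suppose that $d\geq2$ and
$$4g\leq md\leq q^r/(8g+4),$$
or that $K=k(t)$ and $2\leq d\leq q^r+1$. Put $N=n(md+g-1)-u$. Then
$\dim H(E/R)\leq N$ for all $E\in\sF(\beta,d)$, and for every $k[t]$-module $M$
of dimension $e\leq N$,
$$\Pr\big(H(E/R)\simeq M\big)=\frac{1}{(\#M)^u\,\#\Aut(M)}
\prod_{i=N-e+1}^{N}(1-q^{-i})\prod_{i=u}^{u+N-e-1}(1-q^{-i}).$$
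\end{thm}

\begin{cor}\label{gauss}
Fix $u\geq1$. Let $\beta$ and $d$ vary subject to the hypothesis of Theorem
\ref{global}, with $u(\beta)=u$ and $d\to\infty$; for instance, take $r=d$.

(1) For every finite $k[t]$-module $M$,
$$\Pr\big(H(E/R)\simeq M\big)\longrightarrow
\frac{1}{(\#M)^u\,\#\Aut(M)}\prod_{i>u}\zeta_{k[t]}(i)^{-1}.$$

(2) The proportion of $E$ with $H(E/R)=0$, that is, for which $L(E/R)$ equals
the regulator, tends to $\prod_{i\geq u}(1-q^{-i})>0$.

(3) If $u=1$, the average of $\#H(E/R)$ is $N+O(1)$.
\end{cor}

\begin{rem}
Cohen and Lenstra \cite{CL} predict that, away from bad primes, a finite abelian
group $G$ occurs as the class group of a number field of unit rank $u$ with
frequency proportional to $1/((\#G)^u\#\Aut(G))$. Part (1) is this law with
$\mathbb Z$ replaced by $k[t]$, and no prime is excluded. Part (2) corresponds
to Gauss's conjecture on real quadratic fields of class number one, in its
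positive density form. Part (3) corresponds to the conjecture of Hooley and of
Cohen and Lenstra \cite{Ho,CL} that the average class number of
$\mathbb Q(\sqrt p)$ grows linearly in $\log p$.
\end{rem}

We now keep $n$ and $r$ fixed and let the height tend to infinity. The class
module is then presented by a matrix with about $d^2$ entries, which depend on
only $O(d)$ parameters. We can still compute a range of moments that is
exponential in $r$.

A \emph{congruence condition} is a collection of nonempty compact open sets
$U_v\subset M_n(\sO_v)^r$, one for each maximal ideal $v$ of $R$, with
$U_v=M_n(\sO_v)^r$ for almost all $v$. Let $c_v(M)$ be the average of
$$\#\Hom_{k[t]}\big(M,\,E(K_v)/E(\sO_v)\big)$$
over $(A_1,\ldots,A_r)\in U_v$, with respect to Haar measure.

\begin{thm}\label{moments}
Let $\beta$ be a good type of degree $r\geq2$, put $h=n(q^r-1)$, and let $M$ be
a $k[t]$-module of dimension $e<h$.

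(1) Averaging over those $E\in\sF(\beta,d)$ that satisfy a given congruence
condition, we have
$$\lim_{d\to\infty}\Ex\,\#\Sur\big(H(E/R),M\big)=\frac1{(\#M)^u}\prod_vc_v(M).$$
If no condition is imposed, then
$1\leq\prod_vc_v(M)\leq\prod_{i=0}^{e-1}\zeta_R(h-i)$.

(2) Let $n=1$, and suppose that $e+\sum_{\fp\in{\rm Supp}(M)}\deg\fp<q^r-1$.
Averaging over the Drinfeld modules in $\sF(\beta,d)$ with squarefree
discriminant, we have
$$\lim_{d\to\infty}\Ex\,\#\Sur\big(H(E/R),M\big)=\frac1{(\#M)^u}.$$
\end{thm}

The limit in (2) is the Cohen--Lenstra moment. In particular, if
$2\deg\fp<q^r-1$, the $\fp$-torsion of $H(E/R)$ has average size
$1+q^{-u\deg\fp}$. This is the counterpart of the Davenport--Heilbronn theorem
\cite{DH} on the $3$-torsion of class groups of quadratic fields.

Let $S$ be a nonempty finite set of maximal ideals of $k[t]$, and put
$\deg S=\sum_{\fp\in S}\deg\fp$. Write $H_S$ for the $S$-primary part of a
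finite module $H$. For $M$ supported on $S$, put
$$\mu_{u,S}(M)=\frac1{(\#M)^u\,\#\Aut(M)}
\prod_{\fp\in S}\prod_{i>u}\big(1-q^{-i\deg\fp}\big).$$

\begin{thm}\label{local}
Let $M$ be a finite $k[t]$-module supported on $S$. There is a constant $C$,
depending only on $K$, $S$ and $M$, such that for every $n$, every $A_0$ and
every good type $\beta$ of degree $r\geq2$,
$$\limsup_{d\to\infty}\Big|\Pr\big(H(E/R)_S\simeq M\big)-\mu_{u,S}(M)\Big|
\leq C\,q^{-n(q^r-1)/2}.$$
For Drinfeld modules with squarefree discriminant, the right side may be
replaced by $C\,q^{-q^{2r}/(8(\deg S)^2)}$.
\end{thm}

The error is already very small in rank two. Take the real Drinfeld modules of
rank two over $\mathbb F_3[t]$ of a given good type and with squarefree
discriminant. The upper and lower densities of those whose class number is prime
to $t$ are both within $10^{-12}$ of $\prod_{i\geq2}(1-3^{-i})=0.840189\ldots$.

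\begin{rem}
Formula (\ref{cnf}) has been extended to other coefficient rings and to motives
\cite{ANT,CGL2}, and the class modules of cyclotomic function fields are studied
in \cite{AT}. We know of no published result on the distribution of class
modules. The closest statistical result is that of Caruso, Gazda and Lucas
\cite{CGL1}, who find the exact probability that a given prime is a Wieferich
prime by averaging over Drinfeld modules of small height and large rank. Theorem
\ref{global} makes a similar use of large rank. For ideal class groups of
quadratic function fields, the theorems of \cite{EVW,LL} concern one finite
group at a time and require $q$ to be large in terms of it. Here $q$ is
arbitrary. A law at all primes simultaneously is known for random integral
matrices \cite{NW}.

Several ingredients come from elsewhere. Lemma \ref{pres} is a variant of the
description of $H(E/R)$ by shtuka cohomology in \cite{F}. The enumeration of
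pairs of matrices in Section 3 is known in control theory \cite{KP,Ra}. The
filtration in Lemma \ref{onto} is used as in \cite{Su}. The passage from moments
to probabilities in Section 5 follows the inclusion--exclusion method of
\cite{Sa}. Kernels of Cartier operators were counted by heights of subspaces in
\cite{GTW}, for hyperelliptic curves in characteristic three. Our operator is a
sum of terms with different Frobenius twists, so it is not a morphism of vector
bundles. We treat its top term as one and control the others separately.
\end{rem}

\begin{rem}
When $n$ and $r$ are fixed and $d\to\infty$, we do not prove that the error in
Theorem \ref{local} vanishes for squarefree discriminants, nor that a positive
proportion of class modules are trivial. Theorems \ref{moments} and \ref{local}
exclude $r=1$, because their proof varies $A_{r-1}$ as well as $A_r$.
\end{rem}

Section 2 describes the class module by the cohomology of line bundles and
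proves two facts on vector bundles. Theorem \ref{global} and its corollary are
proved in Section 3, Theorem \ref{moments} in Section 4, and Theorem \ref{local}
in Section 5.

\section{Class modules and vector bundles on curves}

\noindent Fix a type $\beta$ of degree $r$ and put $Q=q^r$. Let $\Sigma$ be the
reduced divisor underlying $\infty$, and set
$$D=d\infty,\qquad D'=D-\infty+\Sigma,\qquad D''=D+\Sigma.$$
Thus $D'\leq D\leq D''$ and $\deg D=md$. For a divisor $G$, write
$\Gamma(G)=H^0(X,\sO_X(G))$. If $md>2g-2$, the Riemann--Roch theorem shows that
$\sF(\beta,d)$ is nonempty. The tuples $(A_1,\ldots,A_r)$ in it form a coset of
\begin{equation}\label{coset}
\prod_{s=1}^rM_n\big(\Gamma(q^sD-D')\big).
\end{equation}

Let $\A$ be the ring of adeles of $K$, and $\A(G)$ the group of adeles with
divisor at least $-G$. Put
$$P(G)=\A^n/\big(K^n+\A(-G)^n\big)=H^1(X,\sO_X(-G))^n.$$
If $\deg G>0$, this space has dimension $n(\deg G+g-1)$. We denote by $\pi$ the
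projections $P(G_2)\to P(G_1)$ for $G_1\leq G_2$. Put
$\Lambda_j=z^{-j}\fm_\infty^{\oplus n}\subset K_\infty^n$. By strong
approximation,
$$P(D')=K_\infty^n/(R^n+\Lambda_{d-1}),\qquad
P(D'')=K_\infty^n/(R^n+\Lambda_d).$$

For $E\in\sF(\beta,d)$ and $y\in K_\infty^n$ we have
\begin{equation}\label{scale}
\varphi_E(t)(z^{-d}y)=z^{1-d}\,\widetilde\varphi(y),\qquad
\widetilde\varphi=\sum_{s=0}^rz^{-(q^s-1)d-1}A_s\tau^s.
\end{equation}
The coefficients of $\widetilde\varphi$ are integral, and its reduction is
$\beta$. Its linear term is unipotent, so it lies in ${\rm GL}_n(\sO_\infty)$.
By successive approximation, $\widetilde\varphi$ maps $\Lambda_j$ bijectively
onto itself for each $j\geq0$.

\begin{lem}\label{pres}
Let $E\in\sF(\beta,d)$. The image of $\exp_E$ is the submodule of $E(K_\infty)$
generated by $\Lambda_{d-1}$. The operator $\varphi_E(t)$ induces a $k$-linear
map $\varphi:P(D'')\to P(D')$, and for every $k[t]$-module $M$,
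$$\Hom_{k[t]}\big(H(E/R),M\big)=
\big\{f\in\Hom_k(P(D'),M)\;:\;f\varphi=tf\pi\big\}.$$
\end{lem}

\begin{proof}
We have $A_0\Lambda_j=\Lambda_{j-1}$ for all $j$. By (\ref{scale}),
$\varphi_E(t)\Lambda_j=\Lambda_{j-1}$ for $j\geq d$. In particular $\varphi$ is
well defined. Since $\exp_E$ is a convergent series with linear term the
identity, $\exp_E(\Lambda_j)=\Lambda_j$ for large $j$. The equation
$\exp_E\circ A_0=\varphi_E(t)\circ\exp_E$ and descending induction give this for
all $j\geq d-1$. As $K_\infty^n=\bigcup_{i\geq0}A_0^i\Lambda_{d-1}$, the first
assertion follows. Hence a homomorphism $H(E/R)\to M$ is the same as a
$k$-linear map $f:K_\infty^n\to M$ that kills $R^n+\Lambda_{d-1}$ and satisfies
$f\varphi_E(t)=tf$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rank}]
Since $\beta_r$ is invertible, every zero of $\widetilde\varphi$ in $K_\infty^n$
is integral. Since $\widetilde\varphi$ is bijective on $\Lambda_0$, reduction
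identifies these zeros with $\ker\beta$. So the $t$-torsion of $E(K_\infty)$ has
dimension $\dim\ker\beta$. It lies in $z^{-d}\sO_\infty^n\subset\Lambda_{d-1}$,
hence in the image of $\exp_E$. Let $\Lambda=\ker(\exp_E)$, which is a submodule
of the lattice $\exp_E^{-1}(E(R))$. The map
$\lambda\mapsto\exp_E(A_0^{-1}\lambda)$ then identifies $\Lambda/t\Lambda$ with
this $t$-torsion. Therefore $U(E/R)\simeq\exp_E^{-1}(E(R))/\Lambda$ has rank
$nm-\dim\ker\beta$.
\end{proof}

Let $\Omega$ be the sheaf of differentials of $X$. The residue pairing
identifies the dual of $P(G)$ with $H^0(X,\Omega(G))^n$, whose elements we write
as rows. Let $\sC_s$ be the iterate of the Cartier operator for which
$\sC_s(x^{q^s}\omega)=x\,\sC_s(\omega)$. For $a\in M_n(K)$, the transpose of
$a\tau^s$ under the residue pairing is $\omega\mapsto\sC_s(\omega a)$.

Let $F:X\to X$ be the $Q$-th power Frobenius. It is a finite flat $k$-morphism
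of degree $Q$, with trace map $\sC_r:F_*\Omega\to\Omega$. By duality for $F$,
sending $a$ to the map $\omega\mapsto\sC_r(\omega a)$ gives an isomorphism
\begin{equation}\label{dual}
M_n\big(\Gamma(QG-D')\big)\simeq
\Hom_{\sO_X}\big(F_*\Omega(D')^n,\;\Omega(G)^n\big)
\end{equation}
for every divisor $G$.

\begin{lem}\label{onto}
Under the hypothesis of Theorem \ref{global}, the map
$$M_n\big(\Gamma(QD-D')\big)\to\Hom_k\big(P(D),P(D')\big),\qquad
a\mapsto a\tau^r,$$
is surjective.
\end{lem}

\begin{proof}
We may take $n=1$. Put $\sL=\Omega(D')$, $\lambda=\deg\sL$ and
$\nu=\dim H^0(X,\sL)$. Then $\lambda\leq md+2g-2$ and $\nu\leq md+g-1$. In
particular $\lambda<Q$. Let $\sS=H^0(X,\sL)\otimes\sO_X$, with its evaluation
map to $F_*\sL$. By (\ref{dual}) and transposition, we must show that
$\Hom(F_*\sL,\Omega(D))\to\Hom(\sS,\Omega(D))$ is surjective.

The fibre product of $F$ with itself is $Q$ times the diagonal of $X\times X$.
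Hence $F^*F_*\sL$ is the bundle of jets of $\sL$ of order $Q-1$. It has a
decreasing filtration ${\rm Fil}^i$ with graded pieces
$\sL\otimes\Omega^{\otimes i}$ for $0\leq i<Q$, and $F^*\sS\to F^*F_*\sL$ is
Taylor expansion. A nonzero section of $\sL$ over $\bar k$ vanishes to order at
most $\lambda$ at any point. So $F^*\sS\to F^*F_*\sL/{\rm Fil}^{\lambda+1}$ is
injective on all geometric fibres, and $\sS$ is a subbundle of $F_*\sL$. It now
suffices to prove that $\Ext^1(F_*\sL/\sS,\Omega(D))=0$. By Serre duality, this
means that $\Hom(\sO_X(D),F_*\sL/\sS)=0$.

Suppose there is a nonzero homomorphism. The preimage of its image is a subsheaf
$\sS'\subset F_*\sL$ containing $\sS$, of rank $\nu+1$ and degree $md$. The
induced filtration on $F^*\sS'$ has $\nu+1$ nonzero graded pieces. Each is a
subsheaf of some $\sL\otimes\Omega^{\otimes i}$, and at least $\nu$ of them have
$i\leq\lambda$. Put $g'=\max(0,2g-2)$. Taking degrees gives
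\begin{equation}\label{ineq}
Q\,md\leq(\nu+1)\lambda+(\nu\lambda+Q)g'.
\end{equation}
If $K=k(t)$, then $\lambda=d-2$ and $\nu=d-1$, so $Q\leq d-2$, contrary to the
hypothesis. If $md\geq4g$, then $g'\leq md/2$, $\lambda\leq3md/2$ and
$\nu+1\leq5md/4$. Thus (\ref{ineq}) gives $Q\leq\frac{15}4(2g+1)md$, which is
again contrary to the hypothesis.
\end{proof}

For vector bundles $\sA$ and $\sB$, put
$\chi(\sB,\sA)=\dim\Hom(\sB,\sA)-\dim\Ext^1(\sB,\sA)$. We use the following
consequence of Siegel's formula \cite{DR,GL}: the sum of $1/\#\Aut(\sA)$ over
the isomorphism classes of vector bundles $\sA$ on $X$ of given rank and degree
is finite, and for positive rank it is independent of the degree. The next lemma
is the unfolding argument familiar from the convergence of Eisenstein series.

\begin{lem}\label{flags}
Let $\sE$ be a vector bundle on $X$. The number of filtrations
$0=\sE_0\subset\sE_1\subset\sE_2\subset\sE_3=\sE$ in which $\sE_a/\sE_{a-1}$ is
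locally free of rank $n_a\geq0$ and degree $d_a$ is at most
$$C\cdot\#\Aut(\sE)\cdot q^{\sum_{a<b}(n_ad_b-n_bd_a)},$$
where $C$ depends only on $X$ and the rank of $\sE$.
\end{lem}

\begin{proof}
Give each isomorphism class of filtered bundles the weight $1/\#\Aut$. Those
whose underlying bundle is $\sE$ have total weight equal to the number of
filtrations divided by $\#\Aut(\sE)$. So it suffices to bound the total weight
of all filtered bundles with the given ranks and degrees. The bundles with a
subbundle isomorphic to $\sA$ and quotient isomorphic to $\sB$ have total weight
$$\frac{\#\Ext^1(\sB,\sA)}{\#\Hom(\sB,\sA)\,\#\Aut(\sA)\,\#\Aut(\sB)}.$$
The same holds when $\sA$ is itself filtered. Hence the filtered bundles with
graded pieces $\sA_1,\sA_2,\sA_3$ have total weight
$\prod_{a<b}q^{-\chi(\sA_b,\sA_a)}\prod_a\#\Aut(\sA_a)^{-1}$. By Riemann--Roch,
$-\chi(\sA_b,\sA_a)=n_ad_b-n_bd_a+n_an_b(g-1)$. Now sum over the $\sA_a$ and use
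Siegel's formula.
\end{proof}

\section{Proof of Theorem \ref{global}}

\noindent Let $W$ be a finite dimensional $k$-vector space. A pair
$\Phi\in{\rm End}_k(W)$, $\Phi'\in\Hom_k(k^u,W)$ is called \emph{reachable} if
$\sum_{i\geq0}\Phi^i\Phi'(k^u)=W$. We begin with the known count of such pairs
\cite{KP,Ra}, and include a short proof.

\begin{lem}\label{reach}
If $\dim W=w$, the proportion of reachable pairs is
$\prod_{i=u}^{u+w-1}(1-q^{-i})$.
\end{lem}

\begin{proof}
This is clear for $u=0$, so let $u\geq1$. Put the $u$ columns of $\Phi'$ in a
queue and reveal the vectors of the queue one at a time. Whenever a revealed
vector $x$ is outside the span of the earlier ones, append $\Phi x$ to the
queue. As $\Phi$ is evaluated only on linearly independent vectors, the revealed
vectors are independent and uniform in $W$. The queue becomes empty at the
$u$-th time that a vector falls in the span of the earlier ones. The span is
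then $\sum_i\Phi^i\Phi'(k^u)$. So the required proportion is the probability
that $w+u-1$ independent uniform vectors span $W$, which is the stated product.
\end{proof}

We now prove the theorem. The kernel $I$ of $P(D'')\to P(D)$ is the image of
$z^{-d}\sO_\infty^n$, and it is killed by $\pi:P(D'')\to P(D')$. By
(\ref{scale}), $\varphi(I)$ is the image in $P(D')$ of
$$z^{1-d}\beta(\kappa^n)\subset z^{1-d}\sO_\infty^n/\Lambda_{d-1}.$$
Thus $\varphi(I)$ is the same for all $E\in\sF(\beta,d)$. Since $d\geq2$, we
have $R\cap z^{1-d}\sO_\infty=0$, so $\varphi(I)$ has dimension
$n\deg\Sigma-\dim\ker\beta$. Put $W=P(D')/\varphi(I)$. Then
$$\dim W=n(md-m+g-1)+\dim\ker\beta=N,\qquad\dim P(D)=N+u.$$

The maps $\pi$ and $\varphi$ induce maps $\bar\pi,\bar\varphi:P(D)\to W$. The
first is surjective and independent of $E$. Choose a decomposition
$P(D)=W\oplus k^u$ in which $\bar\pi=(1,0)$, and write
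$\bar\varphi=(\Phi,\Phi')$. A map $f$ as in Lemma \ref{pres} must kill
$\varphi(I)$. So that lemma identifies $\Hom_{k[t]}(H(E/R),M)$, for every $M$,
with the set of $f\in\Hom_k(W,M)$ such that
\begin{equation}\label{cond}
f\Phi=tf,\qquad f\Phi'=0.
\end{equation}
Consequently
$$H(E/R)\simeq W\Big/\sum_{i\geq0}\Phi^i\Phi'(k^u),$$
with $t$ acting through $\Phi$. In particular $\dim H(E/R)\leq N$.

By (\ref{coset}), the family is stable under adding to $A_r$ any
$a\in M_n(\Gamma(QD-D'))$. This adds $a\tau^r$ to $\bar\varphi$. By Lemma
\ref{onto}, the pair $(\Phi,\Phi')$ is therefore uniformly distributed.

We count isomorphisms $H(E/R)\to M$. There are
$q^{eN}\prod_{i=N-e+1}^N(1-q^{-i})$ surjective $k$-linear maps $f:W\to M$. Each
satisfies (\ref{cond}) with probability $q^{-e(N+u)}$. Given (\ref{cond}), the
pair $(\Phi|_{\ker f},\Phi')$ is uniform in $\Hom_k(\ker f\oplus k^u,\ker f)$,
and $f$ induces an isomorphism if and only if this pair is reachable. By Lemma
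\ref{reach}, the average number of isomorphisms is
$$q^{-eu}\prod_{i=N-e+1}^{N}(1-q^{-i})\prod_{i=u}^{u+N-e-1}(1-q^{-i}).$$
This average is also $\#\Aut(M)\Pr(H(E/R)\simeq M)$, which proves the theorem.
\qed

\begin{proof}[Proof of Corollary \ref{gauss}]
We have $\zeta_{k[t]}(i)^{-1}=1-q^{1-i}$. Letting $N\to\infty$ gives (1), and
(2) follows from (1) and (\ref{cnf}). For (3), put
$\eta_e=\prod_{i=1}^e(1-q^{-i})$. Modules of dimension $e$ correspond to
conjugacy classes in $M_e(k)$, so
$$\sum_{\dim M=e}\frac1{\#\Aut(M)}=\frac{q^{e^2}}{\#{\rm GL}_e(k)}
=\frac1{\eta_e}.$$
For $u=1$ the average of $\#H(E/R)$ is thus $\sum_{e=0}^N\eta_N/\eta_e$, and
$\eta_N/\eta_e=1+O(q^{-e})$.
\end{proof}

\section{Proof of Theorem \ref{moments}}

\noindent In this section $\beta$ is good, $r\geq2$ and $d$ is large. We assume
$1\leq e<h$, the case $e=0$ being trivial.

Choose an effective divisor $Z_0$, disjoint from $\Sigma$, such that the
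congruence condition is a union of residue classes modulo $QZ_0$. For large $d$,
all these classes contain the same number of elements of $\sF(\beta,d)$. To
prove (1) we may therefore restrict to one class. Then $\Pr$ and $\Ex$ refer to
a coset of
$$\prod_{s=1}^rM_n\big(\Gamma(q^sD-D'-QZ_0)\big).$$
Put
$$\sE=F_*\Omega(D')^n,\qquad\sH=\sO_X(D-Z_0),\qquad\sG=\Omega\otimes\sH,\qquad
\gamma=\deg\sH.$$
We shall use an auxiliary integer $B\geq1$. Implied constants are independent of
$d$, and also of $B$ unless $B$ appears as a subscript. We have
$\gamma=md+O(1)$. The bundle $\sE$ has rank $nQ$. Since $F_*$ preserves
cohomology, both $\deg\sE$ and $\dim H^0(X,\sE)$ are $n\gamma+O(1)$. Replacing
$d$ by $d+Q$ replaces $\sE$ by $\sE\otimes\sO_X(\infty)$, so $\#\Aut(\sE)\ll1$.

For a divisor $G$, put
$$V(G)=\Hom_k(P(G),M)=H^0(X,\Omega(G))^n\otimes M.$$
Then $V(G_1)\subset V(G_2)$ for $G_1\leq G_2$. Define
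$$\Psi_E:V(D')\to V(D''),\qquad\Psi_Ef=f\varphi-tf\pi.$$
For $f\in V(D')$ and a subspace $T\subset V(D'')$, put
$$p_T(f)=\Pr(\Psi_Ef\in T)/\#T.$$
By Lemma \ref{pres},
\begin{equation}\label{start}
\Ex\,\#\Sur\big(H(E/R),M\big)=\sum_{f\ \text{surjective}}p_0(f).
\end{equation}
The plan is to replace the zero subspace in this sum by a subspace $T$ of
bounded codimension, for which the sum can be computed locally.

Fix a basis of $M$. An element $f\in V(D')$ is then a tuple
$(\omega_1,\ldots,\omega_e)$ of sections of $\sE$, and we regard it also as a
morphism $\sO_X^e\to\sE$. The word \emph{surjective} always refers to the map
$P(D')\to M$; it means that the $\omega_i$ are linearly independent over $k$.
Put
$$W_f=\{a\circ f\;:\;a\in\Hom(\sE,\sG^n)\}\subset
\Hom(\sO_X^e,\sG^n)=V(D-Z_0).$$
By (\ref{dual}), when $A_r$ varies and the other coefficients are fixed,
$\Psi_Ef$ is uniformly distributed on a coset of $W_f$. Hence
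\begin{equation}\label{inv}
p_T(f)\leq1/\#W_f\quad\text{for all }T,\qquad
p_T(f)=p_0(f)\quad\text{if }T\subset W_f.
\end{equation}

Let $\sS_f\subset\sE$ be the saturation of the image of $\sO_X^e$. Its rank is
called the \emph{rank} of $f$. We say that $f$ is \emph{$B$-bounded} if
$$\deg\sS_f\leq B\quad\text{and}\quad\Hom(\sH,\sE/\sS_f)=0.$$
From now on we take
$$Z_B=B\sum_{\deg x\leq B}x,\qquad Z=Z_0+Z_B,\qquad T=V(D-Z),$$
where $x$ runs over closed points of $X$. We need four lemmas.

\begin{lem}\label{tail}
We have
$$\sum_{f\in V(D')}\frac1{\#W_f}\ll1,\qquad
\sum_{f\ \text{\rm not $B$-bounded}}\frac1{\#W_f}\ll q^{-B}+q^{-\gamma}.$$
If $f$ is $B$-bounded of rank $j$, then $1/\#W_f\ll_Bq^{-nj\gamma}$.
\end{lem}

\begin{proof}
Suppose $\sS_f$ has rank $j$ and degree $\delta$. The kernel of
$a\mapsto a\circ f$ is $\Hom(\sE/\sS_f,\sG^n)$. We have
$\dim\Hom(\sE,\sG)\geq\chi(\sE,\sG)$, and $\Ext^1(\sE/\sS_f,\sG)$ is dual to
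$\Hom(\sH,\sE/\sS_f)$. Since $\chi(\sS_f,\sG)=j(\gamma+g-1)-\delta$, we get
\begin{equation}\label{wf}
\frac1{\#W_f}\ll q^{n\delta-nj\gamma}\,\#\Hom(\sH^n,\sE/\sS_f).
\end{equation}
This gives the last assertion. For the others, we count the pairs $(f,f')$ with
$f'\in\Hom(\sH^n,\sE/\sS_f)$, each with weight $q^{n\delta-nj\gamma}$.

Such a pair defines a filtration $\sS_f\subset\sS'\subset\sE$, where
$\sS'/\sS_f$ is the saturation of the image of $f'$. Let $i\leq n$ be the rank
of $\sS'/\sS_f$, and write its degree as $i\gamma+\delta'$. The bundle $\sS_f$
contains a copy of $\sO_X^j$ with quotient of dimension $\delta$. So
$\delta\geq0$ and $\dim H^0(X,\sS_f)\leq\delta+j$. In the same way,
$\delta'\geq0$ and $\dim\Hom(\sH,\sS'/\sS_f)\leq\delta'+i$. Thus a given
filtration arises from $\ll q^{e\delta+n\delta'}$ pairs.

Apply Lemma \ref{flags} with the ranks $j$, $i$, $nQ-j-i$ and the degrees
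$$\delta,\qquad i\gamma+\delta',\qquad(n-i)\gamma-\delta-\delta'+O(1).$$
The number of filtrations with given $(j,i,\delta,\delta')$ is
$$\ll q^{\,nj\gamma-(nQ+i)\delta-(nQ-j)\delta'-(h-j)i\gamma}.$$
The total weight of the pairs with these invariants is therefore
$$\ll q^{-(h-e+i)\delta-(h-j)\delta'-(h-j)i\gamma}
\leq q^{-\delta-\delta'-i\gamma},$$
because $j\leq e<h$. Summing over all invariants gives the first estimate. If
$f$ is not $B$-bounded, then either $\delta>B$, or at least half of the $f'$ are
nonzero and so have $i\geq1$. Summing over the invariants with $\delta>B$ or
$i\geq1$ gives the second estimate.
\end{proof}

The bound just proved does not make the $f$ of rank less than $e$ negligible.
For these we also vary the coefficient $A_{r-1}$.

\begin{lem}\label{low}
Fix $B$, and let $Y$ be the set of $B$-bounded $f$ of rank less than $e$. As
$d\to\infty$,
$$\sum_{f\in Y}p_T(f)\to0,\qquad
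\sum_{f\in Y,\ f\ \text{\rm surjective}}p_0(f)\to0.$$
\end{lem}

\begin{proof}
Let $f\in Y$ have rank $j$. The image of $f:\sO_X^e\to\sE$ has degree between
$0$ and $B$. Its kernel is thus a subbundle $\sR\subset\sO_X^e$ of rank $e-j>0$
and of degree between $-B$ and $0$. By Lemma \ref{flags}, $\sR$ belongs to a
finite set which does not depend on $d$. So we may fix $\sR$. Its generic fibre
is
$$\sR_K=\Big\{c\in K^e\;:\;\sum_ic_i^Q\omega_i=0\Big\}.$$
These relations determine $f$ from $j$ of the $\omega_i$. So there are
$\ll q^{nj\gamma}$ such $f$. Since $p_T(f)\leq1/\#T\ll_Bq^{-ne\gamma}$, the
first sum tends to zero.

Consider the basis of $\sR_K$ in reduced echelon form. If all its entries lie in
$k$, the $\omega_i$ are dependent over $k$ and $f$ is not surjective. Otherwise,
fix a basis vector $c\notin k^e$. Put $Q'=q^{r-1}$ and
$$\omega=\sum_ic_i^{Q'}\omega_i.$$

Suppose first that $\omega=0$. The vector $c^{(Q')}$ is not a $K$-linear
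combination of the $Q$-th powers of the basis vectors. Indeed, the pivot
coordinates would then force $c^{(Q')}=c^{(Q)}$, that is, $c\in k^e$. So the
$\omega_i$ satisfy $e-j+1$ independent $K$-linear relations, which depend only
on $\sR$. There are $\ll q^{n(j-1)\gamma}$ such $f$. By (\ref{inv}) and Lemma
\ref{tail}, they contribute $\ll_Bq^{-n\gamma}$ to the second sum.

Suppose now that $\omega\neq0$. Define a $k$-linear map $\lambda$ on $V(D'')$ by
$\lambda(\nu_1,\ldots,\nu_e)=\sum_ic_i\nu_i$. It kills $W_f$, since $c\in\sR_K$.
Put $G=Q'D-D'-QZ_0$. As $r\geq2$, we may add any $a\in M_n(\Gamma(G))$ to
$A_{r-1}$. This adds $\sC_{r-1}(\omega a)$ to $\lambda(\Psi_Ef)$. Let
$l=\lfloor d/(2Q')\rfloor$. The degree of $G-Q'l\infty$ tends to infinity with
$d$. So for large $d$, the space $\Gamma(G-Q'l\infty)$ contains a nonzero
multiple of a fixed basis of $K$ over $K^{Q'}$. The map
$a\mapsto\sC_{r-1}(\omega a)$ is semilinear and nonzero on $M_n(K)$. Hence it is
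nonzero at some $a_0\in M_n(\Gamma(G-Q'l\infty))$. For $0\leq i\leq l$, it sends
$z^{iQ'}a_0\in M_n(\Gamma(G))$ to $z^i\sC_{r-1}(\omega a_0)$. Its rank over $k$
on $M_n(\Gamma(G))$ is therefore greater than $l$. By (\ref{inv}),
$$p_0(f)=\frac{\Pr(\Psi_Ef\in W_f)}{\#W_f}
\leq\frac{\Pr(\lambda(\Psi_Ef)=0)}{\#W_f}\leq\frac{q^{-l}}{\#W_f}.$$
By Lemma \ref{tail}, these $f$ contribute $\ll q^{-l}$, which tends to zero.
\end{proof}

Define $c_{v,Z}(M)$ in the same way as $c_v(M)$, but counting only the
homomorphisms whose values have poles bounded by $Z$. It equals $1$ for $v$
outside $Z$, and it increases to $c_v(M)$ as $B\to\infty$.

\begin{lem}\label{main}
For fixed $B$ and large $d$,
$$\sum_{f\in V(D')}p_T(f)=\frac1{(\#M)^u}\prod_vc_{v,Z}(M).$$
\end{lem}

\begin{proof}
Let $\overline\Psi_E:V(D')\to V(D'')/T$ be the map induced by $\Psi_E$. Then
$$\sum_fp_T(f)=\frac{\Ex\,\#\ker\overline\Psi_E}{\#T}
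=\frac{\#V(D')}{\#V(D'')}\,\Ex\,\#{\rm coker}\,\overline\Psi_E
=\frac{\Ex\,\#{\rm coker}\,\overline\Psi_E}{(\#M)^{nm}}.$$
We compute the cokernel by duality. For large $d$ we have $\Gamma(Z-D)=0$, so
the kernel of $P(D'')\to P(D-Z)$ is the space of principal parts
$$\Pi=\A(Z-D)^n/\A(-D'')^n.$$
The dual of $V(D'')/T$ is $\Hom_k(M,\Pi)$. The dual of the cokernel consists of
those $\eta:M\to\Pi$ for which
\begin{equation}\label{eta}
\varphi_E(t)\eta(x)-\eta(tx)
\end{equation}
is zero in $P(D')$ for all $x\in M$. The element (\ref{eta}) lies in
$\A(QZ+\infty-D)^n/\A(-D')^n$. For large $d$ we have $\Gamma(QZ+\infty-D)=0$, so
this space injects into $P(D')$. The condition on $\eta$ can therefore be tested
at each place separately.

At a maximal ideal $v$ of $R$, it says that the component
$M\to E(K_v)/E(\sO_v)$ of $\eta$ is $k[t]$-linear.

At a pole $w$ of $z$, write the component of $\eta$ as $z^{-d}y$, with
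$y:M\to(K_w/\fm_w)^n$. By (\ref{scale}), the condition is
$$\widetilde\varphi(y(x))\equiv z^{-1}y(tx)\pmod{\fm_w}
\qquad\text{for all }x\in M.$$
Suppose that the largest pole order of a value $y(x)$ is $\nu>0$. For this $x$
the left side has pole order $Q\nu$, because $\beta_r$ is invertible. The right
side has pole order less than $\nu$, a contradiction. So $y$ has integral
values, and the right side is zero. Taking all $w$ together, the solutions are
the $k$-linear maps $M\to\ker\beta$. There are $(\#M)^{nm-u}$ of them.

Finally, the number of solutions at $v$ depends only on the residues of the
$A_s$ modulo the $v$-part of $QZ$. For large $d$, Riemann--Roch shows that these
residues are independent for different $v$, and uniform subject to the
congruence condition. Averaging gives the lemma.
\end{proof}

\begin{lem}\label{euler}
If $U_v=M_n(\sO_v)^r$, then
$1\leq c_v(M)\leq\prod_{i=0}^{e-1}(1-q_v^{\,i-h})^{-1}$. If $n=1$ and $U_v$ is
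defined by ${\rm ord}_v(A_r)\leq1$, then $c_v(M)=1$.
\end{lem}

\begin{proof}
The zero map gives $c_v(M)\geq1$. A $k$-linear map $M\to(K_v/\sO_v)^n$ extends
to an $\sO_v$-linear map $M\otimes\sO_v\to(K_v/\sO_v)^n$. Let its kernel be $L$,
of colength $\lambda$. At most $q_v^{n\lambda}$ maps have a given kernel $L$.
Let $x_1,\ldots,x_e$ be the images of the basis of $M$. They span an
$\sO_v$-module of length $\lambda$. By the Smith normal form, the $x_i^{(Q)}$
span a module of length $Q\lambda$. So the matrices in $M_n(\sO_v)$ that kill
all the $x_i^{(Q)}$ form a subgroup of index $q_v^{nQ\lambda}$. Once
$A_1,\ldots,A_{r-1}$ are given, $k[t]$-linearity prescribes every
$A_rx_i^{(Q)}$. It therefore holds with probability at most $q_v^{-nQ\lambda}$.
Summing over the sublattices $L$ of $\sO_v^e$, we obtain
$$c_v(M)\leq\sum_L[\sO_v^e:L]^{-h}=\prod_{i=0}^{e-1}(1-q_v^{\,i-h})^{-1}.$$

Now let $n=1$ and ${\rm ord}_v(A_r)\leq1$. Suppose $x\in K_v$ has a pole of
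order $\nu\geq1$. Then $A_rx^Q$ has a pole of order at least $Q\nu-1$, and the
other terms of $\varphi_E(t)x$ have poles of order at most $Q\nu/q$. Since
$r\geq2$, we have $Q\nu-1>Q\nu/q$. So $\varphi_E(t)$ strictly increases pole
orders, and $E(K_v)/E(\sO_v)$ has no nonzero finite submodule.
\end{proof}

\begin{proof}[Proof of part (1)]
Let $f$ be $B$-bounded of rank $e$. Then $f$ is surjective. Moreover
$\sO_X^e\subset\sS_f$ with quotient of dimension at most $B$, so
$\sS_f\subset\sO_X(Z_B)^e$. Since $\Ext^1(\sE/\sS_f,\sG)=0$, every morphism
$\sS_f\to\sG^n$ extends to $\sE$. Hence
$$W_f\supset\Hom(\sO_X(Z_B)^e,\sG^n)=T,$$
and $p_0(f)=p_T(f)$ by (\ref{inv}).

Compare the sum (\ref{start}) with the sum in Lemma \ref{main}. We have just
seen that the terms with $f$ $B$-bounded of rank $e$ agree. In both sums, the
terms with $f$ not $B$-bounded are controlled by (\ref{inv}) and Lemma
\ref{tail}. The remaining terms tend to zero by Lemma \ref{low}. Therefore
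$$\limsup_{d\to\infty}\Big|\Ex\,\#\Sur\big(H(E/R),M\big)
-\frac1{(\#M)^u}\prod_vc_{v,Z}(M)\Big|\ll q^{-B}.$$
As $B\to\infty$, the product increases to $\prod_vc_v(M)$. By Lemma \ref{euler},
this product converges, because $h-i\geq2$ for $i<e$. The same lemma gives the
stated bounds.
\end{proof}

\begin{proof}[Proof of part (2)]
Here $n=1$, and $\Pr$ and $\Ex$ refer again to all of $\sF(\beta,d)$. Write
$H=H(E/R)$. Let $\sF_B$ be the set of $E$ with ${\rm ord}_v(A_r)\leq1$ for all
$v$ of degree at most $B$. Let $\sF_{\rm sf}\subset\sF_B$ be the set of $E$ for
which this holds at all $v$. By part (1) and Lemma \ref{euler},
\begin{equation}\label{trunc}
\lim_{d\to\infty}\Ex\big(\mathbf 1_{\sF_B}\,\#\Sur(H,M)\big)
=\frac1{(\#M)^u}\prod_{\deg v\leq B}(1-q_v^{-2})\prod_{\deg v>B}c_v(M),
\end{equation}
where the last factors are taken without congruence condition.

The element $A_r$ is nonzero and runs over a coset of $\Gamma(G)$, where
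$G=QD-D'$. If ${\rm ord}_v(A_r)\geq2$, then $2\deg v\leq\deg G+\deg\Sigma$. For
$v$ in this range, Riemann--Roch gives
$$\Pr({\rm ord}_v(A_r)\geq2)\leq\frac{\#\Gamma(G-2v)}{\#\Gamma(G)}
\ll q_v^{-2}.$$
So $\Pr(\sF_B\setminus\sF_{\rm sf})\ll q^{-B}$. It follows that
$\Pr(\sF_{\rm sf})$ tends to $\zeta_R(2)^{-1}$.

Let $M_0=\bigoplus_{\fp\in{\rm Supp}(M)}k[t]/\fp$. A composition series of $M$
shows that $\#\Hom(H,M)\leq\#\Hom(H,M_0)^e$, all homomorphisms being
$k[t]$-linear. Hence
$$\#\Sur(H,M)^{1+1/e}\leq\#\Hom(H,M\oplus M_0)
=\sum_{M'\subset M\oplus M_0}\#\Sur(H,M').$$
By hypothesis $\dim(M\oplus M_0)<h$. So by part (1), the right side has bounded
average. H\"older's inequality now gives
$$\Ex\big(\mathbf 1_{\sF_B\setminus\sF_{\rm sf}}\,\#\Sur(H,M)\big)
\ll q^{-B/(e+1)}.$$
Combine this with (\ref{trunc}) and let $B\to\infty$. We find that
$\Ex(\mathbf 1_{\sF_{\rm sf}}\,\#\Sur(H,M))$ tends to
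$(\#M)^{-u}\zeta_R(2)^{-1}$. Dividing by $\Pr(\sF_{\rm sf})$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{local}}

\noindent Only finitely many moments are available, so we need a quantitative
way to recover probabilities from them. For $\fp\in S$ and $j\geq0$, put
$$\ell_\fp=q^{\deg\fp},\qquad
b_{\fp,j}=\ell_\fp^{-ju}\prod_{i=1}^j(\ell_\fp^i-1)^{-1}.$$
The numbers $b_{\fp,j}$ are nonincreasing in $j$, and
$b_{\fp,j}\leq4q^{-j(j+1)/2}$. By Euler's identity,
\begin{equation}\label{eul}
\sum_{j\geq0}(-1)^jb_{\fp,j}=\prod_{i>u}(1-\ell_\fp^{-i}),\qquad
\sum_{j\geq0}b_{\fp,j}=\prod_{i>u}(1+\ell_\fp^{-i})<3.
\end{equation}

\begin{lem}\label{sieve}
Let $M$ be a finite $k[t]$-module supported on $S$, and let $J\geq1$. Let $H$ be
a random finite $k[t]$-module such that
$$\big|(\#M')^u\,\Ex\,\#\Sur(H,M')-1\big|\leq\epsilon$$
for all $M'$ supported on $S$ with $\dim M'\leq\dim M+J\deg S$. Then
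$$\big|\Pr(H_S\simeq M)-\mu_{u,S}(M)\big|\leq
2\Big(\prod_{\fp\in S}(1+b_{\fp,J})-1\Big)+2\cdot3^{\#S}\epsilon.$$
\end{lem}

\begin{proof}
For $f\in\Sur(H,M)$, let $\nu_\fp$ be the dimension of $\ker f/\fp\ker f$ over
$k[t]/\fp$. The map $f$ induces an isomorphism $H_S\to M$ if and only if
$\nu_\fp=0$ for all $\fp\in S$. In terms of Gaussian binomial coefficients, put
$$x_{\fp,j}(f)=\frac{\#\Sur(\ker f,(k[t]/\fp)^j)}{\prod_{i=1}^j(\ell_\fp^i-1)}
=\ell_\fp^{j(j-1)/2}\binom{\nu_\fp}{j}_{\ell_\fp},\qquad
y_\fp(f)=\sum_{j<J}(-1)^jx_{\fp,j}(f).$$
If $\nu_\fp=0$, then $y_\fp(f)=1$. Otherwise the Pascal rule gives
$$y_\fp(f)=(-1)^{J-1}\ell_\fp^{J(J-1)/2}\binom{\nu_\fp-1}{J-1}_{\ell_\fp}.$$
In both cases $|\mathbf 1_{\nu_\fp=0}-y_\fp(f)|\leq x_{\fp,J}(f)$. For real
numbers with $|a_\fp|\leq1$ we have
\begin{equation}\label{prod}
\Big|\prod_\fp a_\fp-\prod_\fp a'_\fp\Big|
\leq\prod_\fp(1+|a_\fp-a'_\fp|)-1.
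\end{equation}
Summing over $f\in\Sur(H,M)$, we obtain
\begin{equation}\label{bonf}
\Big|\#\Aut(M)\,\mathbf 1_{H_S\simeq M}-\sum_f\prod_\fp y_\fp(f)\Big|
\leq\sum_f\Big(\prod_\fp\big(1+x_{\fp,J}(f)\big)-1\Big).
\end{equation}

Let $W=\bigoplus_\fp(k[t]/\fp)^{j_\fp}$, with $0\leq j_\fp\leq J$. For each
$\xi\in\Ext^1_{k[t]}(M,W)$, choose an extension $M_\xi$ representing it. A
surjection $H\to M_\xi$ gives a pair of surjections $f:H\to M$ and
$\ker f\to W$. Each such pair comes from exactly one $\xi$, and from exactly
$\#\Hom_{k[t]}(M,W)$ surjections $H\to M_\xi$. Since
$\#\Ext^1_{k[t]}(M,W)=\#\Hom_{k[t]}(M,W)$, the number of pairs is the mean over
$\xi$ of $\#\Sur(H,M_\xi)$. The hypothesis therefore gives
$$\Big|(\#M)^u\,\Ex\sum_f\prod_\fp x_{\fp,j_\fp}(f)-\prod_\fp b_{\fp,j_\fp}\Big|
\leq\epsilon\prod_\fp b_{\fp,j_\fp}.$$

Expand the products in (\ref{bonf}) and take averages. This shows that
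$$(\#M)^u\,\#\Aut(M)\Pr(H_S\simeq M)\qquad\text{and}\qquad
\prod_\fp\sum_{j<J}(-1)^jb_{\fp,j}$$
differ by at most $\prod_\fp(1+b_{\fp,J})-1+2\cdot3^{\#S}\epsilon$. The first
series in (\ref{eul}) is alternating with nonincreasing terms. So by
(\ref{prod}), the second displayed quantity differs from
$\prod_\fp\prod_{i>u}(1-\ell_\fp^{-i})$ by at most $\prod_\fp(1+b_{\fp,J})-1$.
The lemma follows.
\end{proof}

We now prove the theorem. By enlarging $C$, we may assume that $h=n(q^r-1)$ is
large in terms of $S$ and $M$. Take $J=\lceil\sqrt h\,\rceil$. Then
$\dim M+J\deg S\leq h/2$ and $b_{\fp,J}\leq4q^{-h/2}$. For $s\geq2$ we have
$\log\zeta_R(s)\ll_Kq^{-s}$. So by Theorem \ref{moments} (1), for large $d$ the
hypothesis of Lemma \ref{sieve} holds for $H=H(E/R)$ with
$\epsilon\ll_Kq^{-h/2}$. This gives the first bound.

For Drinfeld modules with squarefree discriminant, let $J$ be the largest
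integer such that
$$\dim M+(J+1)\deg S\leq q^r-2.$$
For large $q^r$ we have $J\geq q^r/(2\deg S)$. By Theorem \ref{moments} (2), the
hypothesis of Lemma \ref{sieve} holds with $\epsilon\to0$ as $d\to\infty$. The
error is thus $\ll_Sq^{-J^2/2}$, which gives the second bound. \qed

\medskip
In the example following Theorem \ref{local}, we have $q=3$, $r=2$, $u=1$,
$S=\{(t)\}$, $M=0$ and $J=6$. Lemma \ref{sieve} bounds the error by
$2\cdot3^{-6}\prod_{i=1}^6(3^i-1)^{-1}<10^{-12}$.

\end{document}
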